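\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath,amscd}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}
\newtheorem{Thm}[Lemma]{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Cor}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Example}[Lemma]{Example}
\newtheorem*{Remark*}{Remark}

\numberwithin{Lemma}{section}
\numberwithin{equation}{section}

\newcommand{\BBB}{\mathcal{B}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\bD}{\bar\Delta}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
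\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{An Integral Tate Theorem for Maximal Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on an abelian variety over $\FF_{q^2}$ with Frobenius $-q$ every torsion class in $H^{2r}(A,\ZZ_p(r))$ is algebraic, where $p$ is the characteristic. In the superspecial case this gives the strong integral Tate conjecture at $p$ in all codimensions. It follows that the Griffiths groups of a supersingular abelian variety over $\overline\FF_p$ are infinite in every intermediate codimension. The cycles come from unitary Deligne--Lusztig varieties.
\end{abstract}

\maketitle

\section*{Introduction}

Let $q=p^m$ be a power of a prime $p$, let $\FF$ be the field with $q^2$ elements, and let $k$ be its algebraic closure. An abelian variety over $\FF$ is called \emph{maximal} if its Frobenius endomorphism is $-q$. Maximal abelian varieties are supersingular, and every supersingular abelian variety over $k$ has a maximal model for infinitely many $q$.

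For a smooth projective variety $X$ over $\FF$ there is a cycle map to logarithmic de Rham--Witt cohomology,
$$
\cl:\CH^r(X)\otimes\ZZ_p\to H^{2r}(X,\ZZ_p(r)).
$$
One says that $X$ satisfies the strong integral Tate conjecture at $p$ if this map is surjective. For a maximal abelian variety $A$ of dimension $g$ the target is rationally spanned by products of divisors. Integrally it is much larger. Its torsion subgroup, which is invisible in crystalline cohomology, has order $q^{2\nu}$ with
\begin{equation}
\label{EqNu}
\tag{$\star$}
\nu=\nu(g,r)=\sum_{a>r}(a-r)\binom ga\binom g{2r-1-a}.
\end{equation}
This number is positive for $2\le r\le g-1$. So the conjecture predicts new cycles on a fixed supersingular abelian variety as the ground field grows. We construct these cycles.

\begin{Thm*}
Let $A$ be a maximal abelian variety over $\FF$ and let $r\ge1$.
\begin{enumerate}
\item Every torsion element of $H^{2r}(A,\ZZ_p(r))$ is the class of a cycle on $A$.
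\item If $A$ is superspecial, then $\CH^r(A)\otimes\ZZ_p\to H^{2r}(A,\ZZ_p(r))$ is surjective.
\end{enumerate}
\end{Thm*}

Here superspecial means that $A_k$ is a product of supersingular elliptic curves. There is no restriction on $p$, $g$ or $r$.

The theorem has consequences for the Griffiths group $\Griff^r$ of homologically trivial cycles modulo algebraic equivalence. For every supersingular abelian variety of dimension $g$ over $k$ and $2\le r\le g-1$, both $\Griff^r/p$ and the $p$-torsion of $\Griff^r$ are infinite. For the $(2r-1)$-th power of a supersingular elliptic curve, $\Griff^r$ contains $(\ZZ/p^{r-1})^j$ for every $j$.

The proof runs as follows. Let $d=r-1$ and $n=2d+1$, and let $C$ be the Fermat curve of degree $q+1$. The Dieudonn\'e module of $C$ has a direct summand which is free on one generator among the Dieudonn\'e modules of maximal abelian varieties. By successive approximation, this reduces the theorem to finding a single cycle of dimension $d$ on $C^n$ on which a certain invariant $\tau$, defined by the Cartier operator, does not vanish. Our cycle is an image of the variety $S$ of isotropic $d$-planes in a hermitian space of dimension $n$. To compute its invariant we embed $S$ in a variety of flags, where $\tau$ becomes a residue. This residue turns out to be the Frobenius splitting of a Grassmannian by its cyclic minors.

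The growth of the torsion reflects the unipotent groups in logarithmic de Rham--Witt cohomology studied by Illusie and Raynaud \cite{IR}. Earlier results on algebraicity mostly concern primes $\ell\ne p$ and cycles of dimension one or codimension two. Schoen \cite{Schoen98} deduces the integral Tate conjecture for one-cycles over $k$ from the Tate conjecture for surfaces. Scavia and Suzuki \cite{SS} prove the strong form for the cube of the Fermat cubic at $\ell\neq p$, with a restriction on $\ell$ in the ordinary case. Extending a result of Schoen \cite{Schoen95}, Gordon and Joshi \cite{GJ} show that $\Griff^2$ of a supersingular abelian variety over $k$ is a $p$-primary torsion group, and they leave open whether it can be non-zero. It is asserted in \cite{Gregory} that this group always vanishes. Our results contradict that assertion. For this reason we verify the simplest case separately in Example \ref{ExDiag}, which takes only a few lines.

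For $d=1$ the invariant $\tau$ is an analogue modulo $p$ of the harmonic volume of Harris \cite{Harris}, and our cycle is a variant of the modified diagonal of Gross and Schoen \cite{GS}. The variety $S$ is the closure of a Deligne--Lusztig variety; its geometry and its Albanese variety are studied by Cheng \cite{Cheng}. The Dieudonn\'e module of $C$ modulo $p$ is determined by Pries and Weir \cite{PW}. The Frobenius splitting that we use is due to Knutson, Lam and Speyer \cite{KLS}.

Two questions are not settled here. We say nothing about non-torsion classes when $A$ is not superspecial, and we prove the analogue of the theorem over $k$ only for $p=2$.

Section \ref{Se1} describes the target of the cycle map, and section \ref{Se2} introduces $\tau$. The basic cycle is constructed in section \ref{Se3}. The theorem is deduced in section \ref{Se4}, and its consequences over $k$ in section \ref{Se5}. The appendix contains the fact about cyclic minors that we need.

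\section{The target of the cycle map}
\label{Se1}

In this section the ground field $\kappa$ is $\FF$ or $k$, and $W=W(\kappa)$ with Frobenius $\sigma$. Let $X$ be smooth and projective over $\kappa$. The Nygaard complex $N^r\subseteq W\Omega^\bullet_X$ is $p^{r-1-i}VW\Omega^i_X$ in degrees $i<r$ and $W\Omega_X^i$ in degrees $i\ge r$. These complexes form a multiplicative filtration. The Frobenius $\varphi$ is divisible by $p^r$ on $N^r$, and we write $\varphi_r=p^{-r}\varphi$. By \cite{BMS} \S8.1, the map $\varphi_r$ and the natural projection induce quasi-isomorphisms
\begin{equation}
\label{EqGr}
N^r/N^{r+1}\simeq\tau_{\le r}\Omega^\bullet_X,\qquad N^r/pN^{r-1}\simeq\Omega_X^{\ge r},
\end{equation}
and there is an exact sequence of complexes of pro-\'etale sheaves
\begin{equation}
\label{EqSyn}
0\to W\Omega^r_{X,\log}[-r]\to N^r\xrightarrow{\varphi_r-1}W\Omega^\bullet_X\to0 .
\end{equation}
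The first term is denoted $\ZZ_p(r)$. We get a functorial boundary map
$$
\partial:H^{2r-1}_{\crys}(X)\to H^{2r}(X,\ZZ_p(r)).
$$
The cycle map $\cl$ is constructed in \cite{Gros}; it is also given by Bloch's formula and $\dlog$. It commutes with inverse images and lifts the crystalline cycle map.

Let $A$ be an abelian variety of dimension $g$ over $\kappa$ with Dieudonn\'e module $M=H^1_{\crys}(A)$, so that $H^j_{\crys}(A)=\Lambda^jM$. Put
$$
N^r\Lambda^jM=\{x\in\Lambda^jM\mid\varphi(x)\in p^r\Lambda^jM\}.
$$

\begin{Lemma}
\label{LeNyg}
For $1\le r\le j$ the natural map identifies $H^j(A,N^r)$ with $N^r\Lambda^jM$.
\end{Lemma}

\begin{proof}
By \eqref{EqGr} the map $H^j(A,N^r)\to\Lambda^jM$ has kernel and cokernel of finite length, and $N^r/p$ is an extension of $\Omega^{\ge r}$ by $\tau_{\le r-1}\Omega^\bullet$. So the length of $H^j(A,N^r/p)$ is at most the sum of the Hodge numbers of degree $j$, which is the rank of $\Lambda^jM$. Hence $H^j(A,N^r)$ is torsion free and embeds in $N^r\Lambda^jM$.

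Choose $M=M_1\oplus M_0$ with $VM=M_1\oplus pM_0$. Then $M=p^{-1}FM_1\oplus FM_0$, and therefore
\begin{equation}
\label{EqNyg}
N^r\Lambda^jM=\bigoplus_a p^{\max(0,r-a)}\Lambda^aM_1\otimes\Lambda^{j-a}M_0 .
\end{equation}
This module is spanned by products with $r$ factors in $VM$. Since $VM$ is the kernel of $M\to H^1(A,\OOO)$, it is the image of $H^1(A,N^1)$. The lemma follows by multiplicativity.
\end{proof}

\begin{Def}
For $r\ge1$ let
$$
U^r(A)=\Lambda^{2r-1}M/(\varphi_r-1)N^r\Lambda^{2r-1}M,\qquad T^r(A)=(\Lambda^{2r}M)^{\varphi=p^r}.
$$
\end{Def}

By \eqref{EqSyn} and Lemma \ref{LeNyg} we have an exact sequence
\begin{equation}
\label{EqUT}
0\to U^r(A)\xrightarrow{\partial}H^{2r}(A,\ZZ_p(r))\to T^r(A)\to0,
\end{equation}
in which $T^r(A)$ is a finite free $\ZZ_p$-module.

\begin{Prop}
\label{PrU}
If $A$ is supersingular, then $U^r(A)$ is annihilated by a power of $p$, so it is the torsion subgroup of $H^{2r}(A,\ZZ_p(r))$. If moreover $\kappa=\FF$, it has order $q^{2\nu(g,r)}$ and maps injectively to $U^r(A_k)$.
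\end{Prop}

\begin{proof}
On $\Lambda^{2r-1}M[\frac1p]$ the operator $\varphi_r$ has slope $-1/2$, so $\varphi_r^{-1}$ is topologically nilpotent. Hence $\varphi_r-1=(1-\varphi_r^{-1})\varphi_r$ is bijective, and its inverse $\sum_{i\geq1}\varphi_r^{-i}$ is bounded. This proves the first assertion.

Let $\kappa=\FF$. The map to $U^r(A_k)$ is injective because the inverse of $\varphi_r-1$ and the lattice \eqref{EqNyg} are compatible with base change. The $\ZZ_p$-linear operator $1-\varphi_r^{-1}$ has unit determinant. So the order of $U^r(A)$ is the index of $\varphi_rN^r\Lambda^{2r-1}M$ in $\Lambda^{2r-1}M$. By \eqref{EqNyg} this submodule has colength \eqref{EqNu} over $W$.
\end{proof}

\begin{Example}
\label{ExExp}
Let $E$ be a maximal elliptic curve over $\FF_{p^2}$, let $m$ be odd, and let $A=E^n_\FF$ with $n=2r-1$. The Dieudonn\'e module of $E$ has a basis $x,y$ with $Fx=y$ and $Fy=-px$. The elements $x^{\otimes n}$ and $y^{\otimes n}$ span a direct summand of $(\Lambda^nM,\varphi)$. Its contribution to $U^r(A)$ is given by the relations $\sigma(a)y^{\otimes n}=p^rax^{\otimes n}$ and $ay^{\otimes n}=-p^{r-1}\sigma(a)x^{\otimes n}$ for $a\in W$. So it is isomorphic to $W/p^{r-1}\cong(\ZZ/p^{r-1})^{2m}$.
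\end{Example}

In the superspecial case the quotient $T^r(A)$ presents no difficulty.

\begin{Prop}
\label{PrT}
If $A$ is maximal over $\FF$ and superspecial, then $T^r(A)=T^r(A_k)$, and this $\ZZ_p$-module is generated by products of divisor classes of $A$.
\end{Prop}

\begin{proof}
Since $\varphi_r^{2m}$ is the identity on $\Lambda^{2r}M$, it acts on $\Lambda^{2r}M\otimes W(k)$ as $1\otimes\sigma^{2m}$. This gives the first assertion. For $r=1$ the cokernel of $\cl$ is finite by Tate's theorem \cite{Tate}. It is also the Tate module of the Brauer group, so it is zero. It remains to show that $T^r(A_k)$ is generated by products of elements of $T^1(A_k)$.

The Dieudonn\'e module of $A_k$ has a basis $x_i,y_i$ with $Fx_i=y_i$ and $Fy_i=px_i$. Over $k$ the lattice $N^r\Lambda^{2r}$ has as a basis the elements $p^{\max(0,(a-b)/2)}\mu$, where $\mu$ is a monomial with $a$ factors $x_i$ and $b$ factors $y_j$. The operator $\varphi_r$ permutes this basis up to sign, so $N^r\Lambda^{2r}=T^r(A_k)\otimes W(k)$. Each basis element is a product of elements $px_i\wedge x_j$, $x_i\wedge y_j$, $y_i\wedge y_j$ of $N^1\Lambda^2$. The assertion follows by faithful flatness.
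\end{proof}

\section{An invariant of cycles modulo $p$}
\label{Se2}

From now on we fix an integer $d\ge1$ and write
$$
r=d+1,\qquad n=2d+1.
$$
Let $X$ be a smooth projective variety over a perfect field $\kappa$ of characteristic $p$. We denote by $B^i\subseteq Z^i\subseteq\Omega_X^i$ the sheaves of locally exact and of closed forms, by $\CCC:Z^i/B^i\cong\Omega^i_X$ the Cartier operator, and by $\tr_X$ the trace map of Serre duality. For $\omega\in H^0(X,B^1)$ let $\beta(\omega)\in H^1(X,\OOO_X)$ be its boundary with respect to
$$
0\to\OOO_X\xrightarrow{f\mapsto f^p}\OOO_X\xrightarrow{\dd}B^1\to0 .
$$
Given $\omega_0,\ldots,\omega_{2d}\in H^0(X,B^1)$, write locally $\omega_0=\dd f_0$ and put
\begin{align*}
\theta&=f_0\,\omega_1\wedge\dots\wedge\omega_d\in H^0(X,\Omega^d/B^d),\\
\beta&=\beta(\omega_{d+1})\cup\dots\cup\beta(\omega_{2d})\in H^d(X,\OOO_X).
\end{align*}
The section $\theta$ is well defined because changing $f_0$ by a $p$-th power changes it by a locally exact form.

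\begin{Def}
If $X$ has dimension $d$, let
$$
\tau_X(\omega_0,\ldots,\omega_{2d})=\tr_X(\CCC(\theta)\cup\beta)\in\kappa .
$$
If $X$ has dimension $n$ and $y\in H^{2r}(X,\ZZ_p(r))$ has image $\bar y\in H^r(X,Z^r)$, let
$$
\tau(y)=\tr_X(\CCC(\bar y\wedge\theta)\cup\beta)\in\kappa.
$$
\end{Def}

The function $\tau_X$ is additive and $p^{-1}$-linear in each variable. The function $\tau$ is a homomorphism, which depends on the given forms. In the next lemma all signs depend only on $d$.

\begin{Lemma}
\label{LeTau}
Assume that $X$ has dimension $n$.
\begin{enumerate}
\item For a morphism $\phi:S\to X$ from a smooth projective variety of dimension $d$ we have $\tau(\cl(\phi_*[S]))=\pm\tau_S(\phi^*\omega_0,\ldots,\phi^*\omega_{2d})$.
\item Let $c\in H^n_{\crys}(X)$ have image $\bar c\in H^n_{\dR}(X)$. If $\tau(\partial c)\ne0$, then the class $\bar c\cup[\omega_0]\cup\dots\cup[\omega_{2d}]\in H^{2n}_{\dR}(X)$ is non-zero.
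\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $y=\cl(\phi_*[S])$. The Gysin map $\phi_*:H^i(S,\Omega^d)\to H^{i+r}(X,\Omega^n)$ of coherent duality preserves traces and is linear over $H^*(X,\OOO)$. It commutes with $\CCC$ because on forms of top degree $\CCC$ is the Gysin map of the Frobenius. So it suffices to show that $\CCC(\bar y\wedge\theta)=\pm\phi_*\CCC(\phi^*\theta)$.

Both sides are defined in $H^r_\Sigma(X,\Omega^n)$, where $\Sigma=\phi(S)$. This group is zero if $\dim\Sigma<d$. Otherwise it injects into its localisation at the generic point of $\Sigma$. Near that point $\Sigma$ is smooth with equations $s_1,\ldots,s_r$, the map $S\to\Sigma$ is finite of some degree $\delta$, and $\theta$ lifts to a form $\tilde\theta$. The class $\bar y$ is $\delta$ times the symbol $\dlog s_1\wedge\dots\wedge\dlog s_r$, and multiplication by this symbol is the Gysin map of $\Sigma\subset X$. The trace of $\phi^*\tilde\theta$ from $S$ to $\Sigma$ is $\delta\tilde\theta|_\Sigma$; in the inseparable case both are zero. Thus $\bar y\wedge\tilde\theta=\pm\phi_*\phi^*\tilde\theta$, and we apply $\CCC$.

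(2) The reductions of $\varphi_r$ and of the inclusion map \eqref{EqSyn} to the exact sequence
$$
0\to Z^r[-r]\to\tau_{\le r}\Omega^\bullet\oplus\Omega^{\ge r}\xrightarrow{(1,-1)}\Omega^\bullet\to0 .
$$
This sequence is split in each degree. Up to sign, its boundary is the morphism of complexes $\Omega^\bullet\to Z^r[-d]$ given by $\dd:\Omega^d\to Z^r$. So for $y=\partial c$ the class $\bar y\wedge\theta$ is, up to sign, the image of $\bar c$ under the morphism $\Omega^\bullet\to(\Omega^n/B^n)[-d]$ given by
$$
\alpha\mapsto\dd\alpha\wedge\theta\equiv\pm\,\alpha\wedge\omega_0\wedge\dots\wedge\omega_d\pmod{B^n}.
$$
In other words, it is the image of $\pm\bar c\cup[\omega_0]\cup\dots\cup[\omega_d]$ under the projection $\Omega^\bullet\to(\Omega^n/B^n)[-n]$. This projection is linear over $Z^0=\OOO_X^p$. Under $\CCC$, multiplication by $\beta(\omega_i)$ corresponds to multiplication by its $p$-th power in $H^1(X,Z^0)$, whose image in $H^1_{\dR}(X)$ is $\pm[\omega_i]$. Hence $\CCC(\bar y\wedge\theta)\cup\beta$ is the image of $\pm\bar c\cup[\omega_0]\cup\dots\cup[\omega_{2d}]$ under an additive map.
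\end{proof}

\begin{Example}
\label{ExDiag}
Let $p=2$, and let $E$ be a supersingular elliptic curve over $k$ with a non-zero invariant form $\omega$. Locally $\omega=\dd f$, and $\CCC(f\,\dd f)=\dd f$. We have $\beta(\omega)\ne0$ since $\omega$ has no global primitive. So $\tau_E(\omega,\omega,\omega)=\tr_E(\omega\cup\beta(\omega))\ne0$.

On $E^3$ take the three forms $\pr_i^*\omega$. The modified diagonal of \cite{GS} is homologically trivial. It is a signed sum of the small diagonal and of six curves, on each of which one of the three forms vanishes. By Lemma \ref{LeTau} (1), $\tau$ is non-zero on its class. But $\tau$ takes values in $k$, so it vanishes on the divisible group of algebraically trivial cycles. Hence $\Griff^2(E^3)\ne0$.
\end{Example}

\section{Construction of the basic cycle}
\label{Se3}

Let $C$ be the curve $x_0^{q+1}+x_1^{q+1}+x_2^{q+1}=0$ over $\FF$. It carries the form
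\begin{equation}
\label{EqOmega}
\omega=\dd\Bigl(\frac{x_0^{q-1}x_1}{x_2^q}\Bigr)=x_0^{q-2}\,\frac{x_0\,\dd x_1-x_1\,\dd x_0}{x_2^q},
\end{equation}
which is regular by adjunction and is annihilated by $\CCC$. So $\omega\in H^0(C,B^1)$.

Let $\VV=\FF_p^n$, with basis $e_i$ and coordinates $t_i$ indexed by $i\in\ZZ/n$. We write $\perp$ for orthogonal complements with respect to the standard bilinear form, and $L^{(p)}$ for the image of a subspace $L$ under the Frobenius of its Grassmannian. Let $G$ and $G'$ be the Grassmannians of subspaces of $\VV$ of dimension $d$ and $d+1$, and let
$$
S=\{L\in G\mid L\subset L^{(q)\perp}\}.
$$
This is the Fano scheme of projective $(d-1)$-planes on the Fermat hypersurface of degree $q+1$ in $\PP^{2d}$. It is smooth and geometrically irreducible of dimension $d$, see the first two theorems of \cite{Cheng}.

\begin{Thm}
\label{ThCycle}
There are morphisms $\phi_0,\ldots,\phi_{2d}:S_\FF\to C$ such that
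$$
\tau_S(\phi_0^*\omega,\ldots,\phi_{2d}^*\omega)\ne0 .
$$
\end{Thm}

The proof occupies this section. By multilinearity it suffices to find forms in the $k$-span of all $\phi^*\omega$ on which $\tau_S$ is non-zero. We first determine enough of this span.

\subsection{Forms on the variety of flags}

Consider the following $\PP^d$-bundles over $G'$ inside $G\times G'$:
$$
Y=\{(L,H)\mid L\subset H\},\qquad Y'=\{(L,H)\mid L\subset H^{(p)}\}.
$$
The relative Frobenius of $Y$ over $G'$ is $\Phi:Y\to Y'$, $(L,H)\mapsto(L^{(p)},H)$. On both varieties let $\OOO(a,b)=(\det L)^{-a}\otimes(\det H)^{-b}$. Writing $K$ for canonical sheaves, we have $K_G=\OOO(-n)$, $K_{G'}=\OOO(-n)$ and
$$
\Omega^1_{Y/G'}=\Hom(H/L,L)=\Lambda^{d-1}L^\vee\otimes\OOO(-2,1),\qquad K_{Y'/G'}=\OOO(-d-1,pd).
$$
Put $q'=q/p$ and let $\EEE=\OOO(q',-1)$ on $Y'$. Then $\Phi^*\EEE=\OOO(q,-1)$ has a canonical connection relative to $G'$, which we denote by $\dd$. Let $\BBB^i\subseteq\Phi_*\Omega^i_{Y/G'}$ be the subbundle of locally exact forms.

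We embed $S$ in $Y$ and in $Y'$ by
$$
\iota(L)=(L,L^{(q)\perp}),\qquad\iota'(L)=(L,L^{(q')\perp}).
$$
The images are the closed subschemes defined by $H^\perp=L^{(q)}$ and by $H^\perp=L^{(q')}$. So the following square is cartesian, where $F_S$ is the Frobenius.
$$
\begin{CD}
S @>{\iota}>> Y\\
@V{F_S}VV @VV{\Phi}V\\
S @>{\iota'}>> Y'
\end{CD}
$$
The composition of $\iota$ with $Y\to G'$ has zero differential. Hence $\iota$ induces a surjection $\iota^*\Omega^1_{Y/G'}\to\Omega^1_S$, which is bijective since both sheaves have rank $d$. We obtain an isomorphism of complexes
\begin{equation}
\label{EqRes}
\iota'^*\Phi_*\Omega^\bullet_{Y/G'}\cong F_{S*}\Omega^\bullet_S .
\end{equation}
The standard isomorphism $\det H\cong\det H^\perp$ trivialises $\iota'^*\EEE$. So a section $\eta$ of $\BBB^1\otimes\EEE$ restricts to an element $\eta|_S$ of $H^0(S,B^1)$.

Let $w_1,\ldots,w_{d-1},a,b$ be independent linear forms on $\VV_k$ and let $w=w_1\wedge\dots\wedge w_{d-1}$. They define Pl\"ucker coordinates $[wa]$, $[wb]$ in $\OOO(1,0)$ and $[wab]$ in $\OOO(0,1)$. On $Y$ we have
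$$
[wa]^2\,\dd\bigl([wb]/[wa]\bigr)=\pm[wab]\cdot w|_L .
$$
Indeed, use $w_j,a,b$ as coordinates on $H$ and write $L$ as $b=\lambda a+\sum\mu_jw_j$. Then $[wb]/[wa]=\lambda$, and $\dd\lambda$ corresponds to the vector in $L$ dual to $a$. It follows that
\begin{equation}
\label{EqEta}
\eta(w,a):=[wa]^{q-2}\,w|_L=\pm\,\dd\Bigl(\frac{[wa]^{q-1}[wb]}{[wab]}\Bigr).
\end{equation}
This is a regular section of $\Omega^1_{Y/G'}\otimes\Phi^*\EEE$ which is generically exact, so it is a section of the subbundle $\BBB^1\otimes\EEE$.

\begin{Lemma}
\label{LeSpan}
Every $\eta(w,a)|_S$ is a $k$-linear combination of forms $\phi^*\omega$ for morphisms $\phi:S_\FF\to C$.
\end{Lemma}

\begin{proof}
Choose a basis $w_1,\ldots,w_{d-1},w_1',\ldots,w'_{d-1},a_0,a_1,a_2$ of the linear forms on $\VV_\FF$ in which the standard hermitian form reads
$$
\sum t_i^{q+1}=\sum\bigl(w_j(w_j')^q+w_j'w_j^q\bigr)+a_0^{q+1}+a_1^{q+1}+a_2^{q+1}.
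$$
The coordinate $[wa_2]$ is not identically zero on $S$. For example, it is non-zero at the point defined by $w'_j=a_0=0$ and $a_1=\epsilon a_2$, where $\epsilon^{q+1}=-1$. If $L\in S$ and $[wa_2]\ne0$ at $L$, then the $w_j$ cut out a line in $L$. This line is isotropic, and its coordinates $a_j$ are proportional to $[wa_j]$. So
$$
\phi=([wa_0]:[wa_1]:[wa_2])
$$
is a rational map from $S_\FF$ to $C$. It is a morphism because $S$ is smooth and $C$ has positive genus.

The space $H=L^{(q)\perp}$ is defined by the linear forms
$$
\sum\bigl(w_j'(v)^qw_j+w_j(v)^qw_j'\bigr)+\sum a_j(v)^qa_j,\qquad v\in L.
$$
Up to a non-zero constant, its Pl\"ucker coordinate $[wa_0a_1]$ is the complementary minor of these equations, which is $[wa_2]^q$. By \eqref{EqOmega} and \eqref{EqEta}, $\phi^*\omega$ is therefore a non-zero multiple of $\eta(w,a_0)|_S$. The same applies to all translates of $\eta(w,a_0)$ under the finite group $SU_n(q)\subset SL_n(\FF)$.

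The space $H^0(G_k,\Lambda^{d-1}L^\vee\otimes\OOO(q-2))$ is an induced module for $SL(\VV^\vee_k)$ with highest weight $\varpi_{d-1}+(q-2)\varpi_d$, where $\varpi_0=0$. Each $\eta(w,a)$ is a highest weight vector for some Borel subgroup, so it lies in the simple socle, see \cite{Jantzen} II.2. The coefficients of the highest weight are less than $q$. By Steinberg's restriction theorem \cite{Steinberg}, such a simple module remains simple under $SU_n(q)$. Hence it is spanned by the translates of $\eta(w,a_0)$.
\end{proof}

\subsection{Reduction to a direct image}

We now work over $\FF_p$. For $i\in\ZZ/n$ consider the cyclic minors
$$
\Delta_i=[t_i\cdots t_{i+d-1}]\in H^0(G,\OOO(1)),\qquad D_i=[t_i\cdots t_{i+d}]\in H^0(G',\OOO(1)),
$$
and put
$$
f_i=\frac{\Delta_i^{q-1}\Delta_{i+1}}{D_i},\qquad\eta_i=\dd f_i\in H^0(Y',\BBB^1\otimes\EEE).
$$
Up to sign the $\eta_i$ are of the form \eqref{EqEta}. The constructions of section \ref{Se2} apply to the complex $\Phi_*\Omega^\bullet_{Y/G'}$ and its twists by powers of $\EEE$. With the relative Cartier operator they give
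$$
\Theta=\CCC(f_0\,\eta_1\wedge\dots\wedge\eta_d)\in H^0(Y',K_{Y'/G'}\otimes\EEE^{d+1}),\qquad\beta(\eta_i)\in H^1(Y',\EEE).
$$
Here $\Theta$ is defined by regular local primitives of $\eta_0$, but at the generic point we may use $f_0$.

Let $\pi:Y'\to G$ be the projection and let $\psi=F_G^{m-1}\circ\pi$, so $\psi(L,H)=L^{(q')}$. Then $K_{Y'/G'}\otimes\EEE^n$ is isomorphic to the relative dualising sheaf $K_\psi=K_{Y'}\otimes\psi^*K_G^{-1}$. Thus we have a class
$$
\xi=\Theta\cup\beta(\eta_{d+1})\cup\dots\cup\beta(\eta_{2d})\in H^d(Y',K_\psi)
$$
and its trace $\psi_*\xi\in H^0(G,\OOO)=\FF_p$.

\begin{Lemma}
\label{LeDirect}
If $\psi_*\xi\ne0$, then $\tau_S(\eta_0|_S,\ldots,\eta_{2d}|_S)\ne0$.
\end{Lemma}

\begin{proof}
The cocycles and coboundaries of $\Phi_*\Omega^\bullet_{Y/G'}$ are subbundles, so their formation commutes with $\iota'^*$. Hence \eqref{EqRes} and the two Cartier operators give an isomorphism $\iota'^*K_\psi\cong K_S$, under which $\tr_S(\iota'^*\xi)$ is the value of $\tau_S$ in question. As $S$ is geometrically connected, we have to show that $\iota'^*\xi\ne0$.

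Let $s=\dim G$, and let $\varepsilon\in H^s(G,K_G)$ be the class of a rational point. The fundamental class of the diagonal in $G\times G$ is a morphism $\OOO_{\mathrm{diag}}\to\pr_1^*K_G[s]$. Its image in $H^s(G\times G,\pr_1^*K_G)=H^s(G,K_G)$ is $\pm\varepsilon$, as one sees on a fibre of $\pr_2$.

Now $\iota'(S)$ is the inverse image of the diagonal under the map $Y'\to G\times G$ with components $\psi$ and $H^\perp$. It has codimension $s$ in the smooth variety $Y'$. So the derived inverse image of $\OOO_{\mathrm{diag}}$ is $\iota'_*\OOO_S$, and $\psi^*\varepsilon:\OOO_{Y'}\to\psi^*K_G[s]$ factors over $\iota'_*\OOO_S$. If $\iota'^*\xi=0$, it follows that $\xi\cup\psi^*\varepsilon=0$. But the trace of this class is $\pm\psi_*\xi$ by the projection formula.
\end{proof}

\begin{Lemma}
\label{LeRed}
If $\psi_*\xi\ne0$ for $q=p$, then $\psi_*\xi\ne0$ for every $q$.
\end{Lemma}

\begin{proof}
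The varieties $Y$ and $Y'$ do not depend on $q$. Let $f_i^\circ$ and $\xi^\circ$ be the objects defined for $q=p$. Then $f_i=\Phi^*(\Delta_i^{q'-1})f_i^\circ$, so
$$
\xi=\pi^*(\Delta_0\cdots\Delta_{2d})^{q'-1}\cdot\xi^\circ .
$$
Hence $\psi_*\xi$ is the product of the constant $\pi_*\xi^\circ$ and the trace of $(\Delta_0\cdots\Delta_{2d})^{q'-1}$ under $F_G^{m-1}$. The latter is non-zero by Proposition \ref{PrSplit}.
\end{proof}

\subsection{Calculation of the residue}

In this subsection $q=p$, so that $\psi=\pi$ and $\EEE=\OOO(1,-1)$. Then $\Theta$ is a section of $\OOO(0,pd-d-1)$.

\begin{Lemma}
\label{LeTheta}
Up to a non-zero constant, $\Theta=D_0^{p-2}(D_1\cdots D_{d-1})^{p-1}$.
\end{Lemma}

\begin{proof}
We compute over the function field of $G'$ and choose a basis of $H$. The $\Delta_i$ are then linear forms on the generic fibre $\PP^d$ of $Y$, given by elements of $\Lambda^dH^\vee$. For $0\le j,l\le d$ the product $\Delta_j\wedge t_{d+l}$ is zero if $l<j$ and equal to $D_j$ if $l=j$. Since $t_d\wedge\dots\wedge t_{2d}=D_d$, we get the first of the following formulas, and the second follows by cyclic symmetry:
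\begin{equation}
\label{EqDet}
\det(\Delta_0,\ldots,\Delta_d)=\pm D_0\cdots D_{d-1},\quad\det(\Delta_1,\ldots,\Delta_{d+1})=\pm D_1\cdots D_d .
\end{equation}
In particular $\Delta_{d+1}=\sum_{j=0}^dc_j\Delta_j$ with $c_0=\pm D_d/D_0$.

Let $u_j=\Delta_{j+1}/\Delta_j$, so that $f_j=\Delta_j^pu_j/D_j$. Put $\Upsilon=\dlog u_0\wedge\dots\wedge\dlog u_{d-1}$. Modulo exact forms we have
$$
u_0\,\dd u_1\wedge\dots\wedge\dd u_d\equiv\pm u_d\,\dd u_0\wedge\dots\wedge\dd u_{d-1}=\pm\frac{\Delta_{d+1}}{\Delta_0}\Upsilon\equiv\pm c_0\Upsilon .
$$
The last step holds because $(\Delta_j/\Delta_0)\Upsilon=u_0\cdots u_{j-1}\Upsilon$ is exact for $1\le j\le d$. The relative Cartier operator is linear over $\OOO_{Y'}$, and it maps $\Upsilon$ to the form $\Upsilon'$ on $Y'$ given by the same formula. As $\Delta_j^p=\Phi^*\Delta_j$, we obtain
$$
\Theta=\pm\frac{c_0}{D_0\cdots D_d}\,\Delta_0\cdots\Delta_d\,\Upsilon' .
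$$
On the generic fibre of $Y'$, the form $\Delta_0\cdots\Delta_d\,\Upsilon'$ is the standard generator of $K_{\PP^d}(d+1)$ times the determinant of the linear forms $\Delta_0,\ldots,\Delta_d$, up to sign. There this determinant is the $p$-th power of the one in \eqref{EqDet}. The lemma follows.
\end{proof}

\begin{Prop}
\label{PrResidue}
We have $\pi_*\xi\ne0$.
\end{Prop}

\begin{proof}
Let $f$ be a regular local primitive of $\eta_i$. Then $\Delta_i^{p-1}\Delta_{i+1}-D_if$ is horizontal, so it is equal to $\Phi^*\rho_i$ for a local section $\rho_i$ of $\OOO(1,0)$ on $Y'$. The differences of the various $\rho_i/D_i$ form a cocycle for $\pm\beta(\eta_i)$. Hence $\pm\xi$ is the image of the local cohomology class with numerator $\Theta\rho_{d+1}\cdots\rho_{2d}$ and denominators $D_{d+1},\ldots,D_{2d}$. It is supported on the subscheme
$$
R=\{D_{d+1}=\dots=D_{2d}=0\}\subset Y'.
$$

We determine $R$ over the generic point of $G$. Let $\bar\VV=\VV/\langle e_d\rangle$, with the coordinates $t_{d+1},\ldots,t_{3d}$ in this order. Let $\bar G$ be the Grassmannian of $d$-planes $\bar H\subset\bar\VV$, viewed as the subvariety of $G'$ where $e_d\in H$. For $1\le j\le2d$ let $\bD_j$ be the cyclic minor of $\bar G$ that begins with $t_{d+j}$.

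The minors $D_{d+1},\ldots,D_{2d}$ do not involve $t_d$, so they vanish on $\bar G$. The normal bundle of $\bar G$ is $\bar\VV/\bar H$. For $1\le j,l\le d$ the derivative of $D_{d+j}$ in the normal direction $e_{2d+l}$ is zero if $l>j$, and it is $\pm\bD_j$ if $l=j$. The exterior product of these $d$ directions is the section $\pm\bD_1$ of $\det(\bar\VV/\bar H)=\OOO(1)$. So the Jacobian determinant of $D_{d+1},\ldots,D_{2d}$ along $\bar G$ is
\begin{equation}
\label{EqJac}
\mathrm{Jac}=\pm\bD_2\cdots\bD_d .
\end{equation}

Let $G^\circ\subset G$ be the open set where $e_d\notin L$, and let $R_0\subset Y'$ be the subscheme where $L\in G^\circ$ and $H\in\bar G$. There the condition $L\subset H^{(p)}$ means that the image $\bar L$ of $L$ in $\bar\VV$ is $\bar H^{(p)}$. So we have a cartesian square whose horizontal arrows are affine bundles:
\begin{equation}
\label{EqSquare}
\begin{CD}
R_0 @>{\bar H}>> \bar G\\
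@V{\pi}VV @VV{F_{\bar G}}V\\
G^\circ @>{\bar L}>> \bar G .
\end{CD}
\end{equation}
Over a geometric generic point $L=L_1^{(p)}$ of $G$, the reduced fibre of $\pi$ is the space of lines in $\VV/L_1$. On it $D_{d+1},\ldots,D_{2d}$ are linear forms. They are independent by the same triangularity as above, so their only common zero is $e_d$. Together with \eqref{EqJac} this shows that $R$ and $R_0$ agree as schemes over a dense open subset of $G$. Over that subset, $\pm\xi$ is the Gysin image of the section
$$
\lambda=\Theta\rho_{d+1}\cdots\rho_{2d}/\mathrm{Jac}
$$
of the relative dualising sheaf $K_{R_0/G^\circ}$. By transitivity of traces, $\pm\pi_*\xi$ is the trace of $\lambda$ under $R_0\to G^\circ$.

It remains to compute $\lambda$. On $\Phi^{-1}(R_0)$ the projection $L\to\bar H$ is an isomorphism, which identifies $\Delta_{d+j}$ with $\bD_j$ for $1\le j\le d+1$. So under the isomorphism $\OOO(1,0)\cong\OOO(0,p)$ on $R_0$ we have
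$$
\rho_{d+j}=\bD_j^{p-1}\bD_{j+1}\qquad(1\le j\le d).
$$
For $0\le i\le d-1$ the restriction of $D_i$ to $\bar G$ is $\pm\bD_{d+1+i}$. By Lemma \ref{LeTheta} and \eqref{EqJac}, the divisor of $\lambda$ on $R_0$ is thus the divisor of
$$
\frac{\bD_{d+1}^{p-2}(\bD_{d+2}\cdots\bD_{2d})^{p-1}\cdot\bD_1^{p-1}(\bD_2\cdots\bD_d)^p\bD_{d+1}}{\bD_2\cdots\bD_d}=(\bD_1\cdots\bD_{2d})^{p-1}.
$$
By \eqref{EqSquare}, $K_{R_0/G^\circ}$ is the inverse image of $K_{\bar G}^{1-p}$, and every unit on $R_0$ is constant. Hence $\lambda$ is a non-zero constant multiple of the inverse image of the section $(\bD_1\cdots\bD_{2d})^{p-1}$ of $K_{\bar G}^{1-p}$. Traces commute with the flat base change \eqref{EqSquare}. So the trace of $\lambda$ is non-zero by Proposition \ref{PrSplit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThCycle}]
Let $q$ be arbitrary again. Proposition \ref{PrResidue} and Lemmas \ref{LeRed} and \ref{LeDirect} give $\tau_S(\eta_0|_S,\ldots,\eta_{2d}|_S)\ne0$. Expand each argument according to Lemma \ref{LeSpan}. One of the resulting terms is non-zero.
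\end{proof}

\section{Proof of the main theorem}
\label{Se4}

Let $W=W(\FF)$. The curve $C$ has genus $q(q-1)/2$ and $q^3+1$ rational points, so its Jacobian $J$ is maximal. We embed $C$ in $J$ by means of a point $o\in C(\FF)$ with $x_1=0$, and write $Q=H^1_{\crys}(J)=H^1_{\crys}(C)$.

\begin{Lemma}
\label{LeFree}
There is a decomposition of $W$-modules $Q=We\oplus Q'$ with the following properties.
\begin{enumerate}
\item The image of $Q'$ in $H^1_{\dR}(C)$ is orthogonal to $[\omega]$.
\item Let $M$ be the Dieudonn\'e module of a maximal abelian variety over $\FF$ and let $x\in M$. Then there is a homomorphism of Dieudonn\'e modules $h_x:Q\to M$ with $h_x(e)=x$ and $h_x(Q')\subseteq\sum_{j\ge1}(WF^jx+WV^jx)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The group $\mu_{q+1}^2$ acts on $C$ by scaling $x_1$ and $x_2$. As is well known, $Q$ is the direct sum of eigenspaces of rank one for the characters $(a,b)\in(\ZZ/(q+1))^2$ with $a$, $b$, $a+b$ non-zero. The characters of the regular forms are those represented by $a,b\ge1$ with $a+b\le q$. The form $\omega$ has character $(1,1)$.

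For $j\in\ZZ/2m$ let $Q_j$ be the eigenspace of $(p^j,p^j)$. These are distinct, and $F$ maps $Q_j$ to $Q_{j+1}$. So their sum $P$ is a direct summand of the Dieudonn\'e module $Q$. Modulo $p$, the space $Q_j$ consists of regular forms precisely for $0\le j<m$. The regular forms are the kernel of $F$ on $Q/p$. Hence
$$
VQ_{j+1}=Q_j\quad(0\le j<m),\qquad FQ_j=Q_{j+1}\quad(m\le j<2m).
$$
Let $e$ generate $Q_m$, and let $Q'$ be the sum of all other eigenspaces of $Q$. Since $Q_m$ has character $(-1,-1)$, we get (1).

The elements $e$, $Fe,\ldots,F^me$, $Ve,\ldots,V^{m-1}e$ form a basis of $P$. On $Q$ and on $M$ we have $F^{2m}=-q$, and therefore $F^m=-V^m$. It follows that the $W$-linear map $P\to M$ given on this basis by $F^je\mapsto F^jx$ and $V^je\mapsto V^jx$ commutes with $F$ and $V$. We extend it by zero on the remaining eigenspaces.
\end{proof}

\begin{Prop}
\label{PrUniv}
There is a homologically trivial cycle $z\in\CH^r(J^n)$ with $\cl(z)=\partial c$, where $c$ lies in the K\"unneth summand $Q^{\otimes n}$ of $H^n_{\crys}(J^n)$ and the coefficient of $e^{\otimes n}$ in $c$ is a unit.
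\end{Prop}

\begin{proof}
On $C^n$ we define $\tau$ by the forms $\pr_i^*\omega$. Let $\phi:S_\FF\to C^n$ have the components given by Theorem \ref{ThCycle}. Choose $1\ne\zeta\in\mu_{q+1}$, and let $\gamma$ be the automorphism of $C$ that multiplies $x_1$ by $\zeta$. It fixes $o$, and $\gamma^*\omega=\zeta\omega$. Let $\gamma_i$ be its action on the $i$-th factor of $C^n$ and put
$$
z_1=\prod_i(1-\gamma_{i*})\,\phi_*[S]\in\CH^r(C^n).
$$
By Lemma \ref{LeTau} (1),
$$
\tau(\cl(z_1))=\pm(1-\zeta^{1/p})^n\,\tau_S(\phi_0^*\omega,\ldots,\phi_{2d}^*\omega)\ne0 .
$$
The operator $1-\gamma_*$ annihilates $H^2(C)$, and every K\"unneth component of degree $2r=n+1$ has a factor $H^2(C)$. So $z_1$ is trivial in crystalline cohomology, and likewise in geometric $\ell$-adic cohomology.

Let $\Gamma$ be the divisor class on $C\times J$ of the normalised Poincar\'e bundle. It is trivial on $C\times0$, and its restriction to $C\times C$ is $\Gamma_C=[\mathrm{diag}]-[o\times C]-[C\times o]$. Let $z\in\CH^r(J^n)$ be the image of $z_1$ under the correspondence $\Gamma^{\times n}$. Since $\gamma$ fixes $o$, we have $\Gamma_C\circ(1-\gamma)=1-\gamma$. Hence the restriction of $z$ to $C^n$ is $z_1$. Moreover $0_i^*z=0$, where $0_i$ is the endomorphism of $J^n$ that sets the $i$-th coordinate to zero.

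The cycle $z$ is homologically trivial, so $\cl(z)=\partial c$ for some $c$ by \eqref{EqUT}. We may replace $c$ by $\prod_i(1-0_i^*)c$, which lies in $Q^{\otimes n}$. Then $\cl(z_1)=\partial(c|_{C^n})$. By Lemma \ref{LeTau} (2), the reduction of $c$ pairs non-trivially with $[\omega]^{\otimes n}$. By Lemma \ref{LeFree} (1), the coefficient of $e^{\otimes n}$ is therefore a unit.
\end{proof}

\begin{proof}[Proof of the Theorem]
By \eqref{EqUT} and Proposition \ref{PrT}, assertion (2) follows from (1). As $U^1(A)=0$, we may assume that $r=d+1\ge2$. Let $M$ be the Dieudonn\'e module of $A$, and let $I\subseteq\Lambda^nM$ be the subgroup of all $y$ such that $\partial y$ is the class of a homologically trivial cycle. It is open by Proposition \ref{PrU}. We have to show that $I=\Lambda^nM$.

By Tate's theorem at $p$, see \cite{WM}, $\Hom(A,J)\otimes\ZZ_p$ is the group of homomorphisms of Dieudonn\'e modules $Q\to M$. Given $x_1,\ldots,x_n\in M$, we can thus approximate the maps $h_{x_i}$ by homomorphisms $A\to J$. Take the inverse image of $z$ under the resulting map $A\to J^n$. Since $I$ is open, we find that
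\begin{equation}
\label{EqI}
(h_{x_1}\wedge\dots\wedge h_{x_n})(c)\in I .
\end{equation}

Define Dieudonn\'e submodules of $M$ by $M^0=M$ and $M^{j+1}=FM^j+VM^j$. Let $\Fil^s\subseteq\Lambda^nM$ be generated by the products $x_1\wedge\dots\wedge x_n$ with $x_i\in M^{j_i}$ and $\sum j_i\ge s$. For such $x_i$, Lemma \ref{LeFree} (2) shows that the element \eqref{EqI} is congruent modulo $\Fil^{s+1}$ to $c_0\,x_1\wedge\dots\wedge x_n$, where $c_0$ is the coefficient of $e^{\otimes n}$ in $c$. As $c_0$ is a unit of $W$, we may replace $x_1$ by $c_0^{-1}x_1$. This gives
$$
\Fil^s\subseteq I+\Fil^{s+1}
$$
for all $s\ge0$. Since $F$ and $V$ are topologically nilpotent, $\Fil^s\subseteq I$ for large $s$. Hence $I=\Fil^0=\Lambda^nM$.
\end{proof}

\section{Passage to the algebraic closure}
\label{Se5}

Let $\bar A$ be a supersingular abelian variety of dimension $g$ over $k$. The group of algebraically trivial cycle classes on $\bar A$ is divisible, while $H^{2r}(\bar A,\ZZ_p(r))$ has no non-zero divisible subgroup by \eqref{EqUT} and Proposition \ref{PrU}. So the cycle map induces a homomorphism
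\begin{equation}
\label{EqGriff}
\Griff^r(\bar A)\to U^r(\bar A).
\end{equation}
The group $\Griff^r(\bar A)$ is torsion, see the proof of \cite{GJ} Theorem 5.1.

Whenever $m$ is sufficiently divisible, $\bar A$ has a model $A_0$ over $\FF$ with Frobenius $q$. Its quadratic twist $A$ is maximal. By the Theorem and Proposition \ref{PrU}, the image of \eqref{EqGriff} contains the group $U^r(A)$ of order $q^{2\nu(g,r)}$.

\begin{Cor}
For $2\le r\le g-1$ the groups $\Griff^r(\bar A)/p$ and $\Griff^r(\bar A)[p]$ are infinite. If $E$ is a supersingular elliptic curve over $k$, then $\Griff^r(E^{2r-1})$ contains $(\ZZ/p^{r-1})^j$ for every $j$.
\end{Cor}

\begin{proof}
In the given range $\nu(g,r)>0$, so the image of \eqref{EqGriff} is infinite. It is annihilated by a power of $p$, so it is also infinite modulo $p$. A torsion group which is infinite modulo $p$ has infinitely many elements of order $p$.

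The curve $E$ has a maximal model over $\FF_{p^2}$. By Example \ref{ExExp}, for every odd $m$ some finite subgroup of $\Griff^r(E^{2r-1})$ has $(\ZZ/p^{r-1})^{2m}$ as a quotient, and hence as a subgroup.
\end{proof}

\begin{Cor}
\label{CorTwo}
Let $p=2$. Then every torsion element of $H^{2r}(\bar A,\ZZ_2(r))$ is algebraic. If $\bar A$ is superspecial, $\CH^r(\bar A)\otimes\ZZ_2\to H^{2r}(\bar A,\ZZ_2(r))$ is surjective for all $r$.
\end{Cor}

\begin{proof}
Let $\bar M$ be the Dieudonn\'e module of $\bar A$, and let $M_0\subset\bar M$ be that of $A_0$. After enlarging $\FF$, any given finite subset of $\bar M$ lies in $M_0+2\bar M$. The Dieudonn\'e module of the twist $A$ is $aM_0$, where $a$ is a unit of $W(k)$ with $\sigma^{2m}(a)=-a$. The reduction of $a$ lies in $\FF$, so $aM_0$ and $M_0$ have the same image in $\bar M/2$. Hence the algebraic classes surject onto $U^r(\bar A)/2$. Since $U^r(\bar A)$ is annihilated by a power of $2$, they exhaust it. The last assertion now follows from Proposition \ref{PrT}.
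\end{proof}

\begin{Remark*}
For odd $p$ the images of $M_0$ and $aM_0$ in $\bar M/p$ are different, and this argument gives only the subgroup of $U^r(\bar A)$ generated by the maximal models. We do not prove Corollary \ref{CorTwo} in that case.
\end{Remark*}

\appendix

\section{Cyclic minors}

The following fact is known, see \cite{KLS}. We include a proof by the method of initial terms of Knutson \cite{Knutson}. Let $0<a<b$, let $G$ be the Grassmannian of $a$-planes in $\FF_p^b$, and let $\Pi$ be the product of the $b$ Pl\"ucker coordinates with cyclically consecutive indices. It is a section of $\OOO(b)\cong K_G^{-1}$.

\begin{Prop}
\label{PrSplit}
For every $j\ge0$, the trace map $H^0(G,K_G^{1-p^j})\to H^0(G,\OOO)$ of $F_G^j$ is non-zero on $\Pi^{p^j-1}$.
\end{Prop}

\begin{proof}
Use the chart of row spaces of matrices $(1\,|\,X)$, where $X=(x_{il})$ has $a$ rows and $b-a$ columns. There the trace maps a monomial $x^\alpha$ to $x^{(\alpha+1)/p^j-1}$ if all these exponents are integers, and to zero otherwise. The trace of a global section is constant, so it is the coefficient of $\prod x_{il}^{p^j-1}$.

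The Pl\"ucker coordinate that begins with the first column is $1$. For $1\le h\le b-1$, the one that begins with column $h+1$ is up to sign the minor of $X$ whose antidiagonal consists of all $x_{il}$ with $i+l=h+1$. Choose a monomial order in which the initial term of every minor is its antidiagonal product. For instance, take the lexicographic order that reads the rows from the top, each from right to left. Then the initial term of $\Pi$ is $\pm\prod x_{il}$, so the required coefficient is $\pm1$.
\end{proof}

\end{document}
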